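\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand\C{{\mathbb C}}
\newcommand\R{{\mathbb R}}
\newcommand\Q{{\mathbb Q}}
\newcommand\cM{\mathcal{M}}
\newcommand\cB{\mathcal{B}}
\newcommand\cC{\mathcal{C}}
\newcommand\cP{\mathcal{P}}
\newcommand\cN{\mathcal{N}}
\newcommand\cO{\mathcal{O}}
\newcommand\eps{\varepsilon}
\renewcommand\phi{\varphi}
\renewcommand\Re{\operatorname{Re}}
\newcommand\diam{\operatorname{diam}}
\newcommand\id{\mathrm{id}}

\begin{document}

\title{The topology of the space of polynomial basins}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cM_d$ be the moduli space of complex polynomials of degree $d$, and let $\cB_d$ be the space of their basins of infinity. DeMarco and Pilgrim proved that the projection $\pi:\cM_d\to\cB_d$ has connected fibers. We show that the fibers are cell-like and, more strongly, that $\pi$ is the limit of a continuous family of homeomorphisms. Thus $\cB_d$ is homeomorphic to $\cM_d$ in every degree, and the basins of monic centered polynomials form a Euclidean space of dimension $2d-2$. The proof rests on a contracting holomorphic vector field, defined on the manifold of polynomials whose dynamics above a given height is prescribed.
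\end{abstract}


\maketitle

\section{Introduction}

The {\em basin of infinity} $X(f)$ of a complex polynomial $f$ of degree $d\geq 2$ is the set of points with unbounded orbit. It carries a height function, the escape rate
$$G_f(z)=\lim_{n\to\infty} d^{-n}\log^+|f^n(z)|,$$
and it is exhausted by the forward-invariant domains $X_t(f)=\{G_f>t\}$, $t>0$.

Passing from $f$ to the restriction $f|X(f)$ loses a great deal of information. All polynomials with connected Julia set become identified, for example, and for $d\geq3$ uncountably many other continua in parameter space are collapsed as well. The purpose of this article is to show that this collapsing does not change the topological type of parameter space.

\subsection{Approximation by homeomorphisms}
Write $\cM_d$ for the space of degree $d$ polynomials up to affine conjugacy, $\cB_d$ for the space of restrictions $f|X(f)$ up to conformal conjugacy, and
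$$\pi:\cM_d\to\cB_d$$
for the projection. We give $\cB_d$ the quotient topology; by \cite[Lemma 3.3]{DP1} this is the Gromov-Hausdorff topology of DeMarco and Pilgrim. Their main theorem \cite[Theorem 1.1]{DP1} says that $\pi$ is proper, has connected fibers, and is a homeomorphism on the shift locus, where all critical points escape.

The space $\cM_d$ is an orbifold, finitely covered by the space $\cP_d\simeq\C^{d-1}$ of monic centered polynomials. There is a corresponding projection $\tilde\pi:\cP_d\to\tilde\cB_d$, in whose definition conjugacies are required to be tangent to the identity at infinity. We prove:

\begin{theorem}\label{main}
For every $d\geq2$ there is a continuous family of maps
$$\theta_s:\cM_d\to\cB_d,\qquad 0\leq s\leq 1,$$
with $\theta_0=\pi$, such that for each $s>0$:
\begin{enumerate}
\item $\theta_s$ is a homeomorphism;
\item for every $f$, the basins $\theta_s(f)$ and $\pi(f)$ are conformally conjugate above height $s$.
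\end{enumerate}
The maps $\theta_s$ can be taken to agree with $\pi$ on any given closed subset of $\cM_d$ which is a union of one-point fibers. The same statements hold for $\tilde\pi$. In particular, $\cB_d$ is homeomorphic to $\cM_d$, and $\tilde\cB_d$ is homeomorphic to $\R^{2d-2}$.
\end{theorem}

A compact subset of an $n$-manifold is {\em cellular} if it has arbitrarily small neighborhoods homeomorphic to a closed $n$-ball. A compact subset of a manifold or orbifold is {\em cell-like} if it can be contracted to a point within each of its neighborhoods. Such sets are connected and have the \v Cech cohomology of a point. On the way to Theorem \ref{main} we obtain:

\begin{theorem}\label{cellular}
Every fiber of $\tilde\pi$ is cellular in $\cP_d$, and every fiber of $\pi$ is cell-like.
\end{theorem}

For one particular fiber, the connectedness locus $\cC_d$, this is a theorem of Douady and Hubbard \cite{DH} when $d=2$, of Branner and Hubbard \cite{BH1} when $d=3$, and of Lavaurs \cite{La} for all $d$. In degree $3$ the other fibers are points or copies of the Mandelbrot set \cite{BH2}. In any degree, the fiber is a point when the Julia set is a Cantor set \cite{YZ,Zh}. For a general fiber in degree $d\geq4$, we know of no earlier topological result beyond connectedness. We do not use these results, so we also obtain a new proof that the fibers are connected. Note that Theorem \ref{main} is not a formal consequence of Theorem \ref{cellular}: a quotient of Euclidean space with cellular fibers need not be a manifold \cite{Bi2}.

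\subsection{Loci defined by the basin}
Theorem \ref{main} has local and equivariant versions (Theorem \ref{general}). They show that the topology of a locus defined by basin dynamics can be studied on either side of $\pi$. Let $M(f)$ be the largest height of a critical point of $f$.

\begin{cor}\label{loci}
Let $d\geq 2$.
\begin{enumerate}
\item For every open set $O\subset\cB_d$, the map $\pi:\pi^{-1}(O)\to O$ is homotopic to a homeomorphism.
\item For every subset $S\subset\cB_d$, the map $\pi:\pi^{-1}(S)\to S$ induces an isomorphism on \v Cech cohomology.
\item The loci $\{M=1\}$ in $\cM_d$ and in $\cB_d$ are homeomorphic.
\item The set of real polynomials in a fiber of $\tilde\pi$ is empty or cellular in $\R^{d-1}$. The basins of real polynomials form a subspace of $\tilde\cB_d$ homeomorphic to $\R^{d-1}$.
\end{enumerate}
\end{cor}

Part (2) applies to the topological conjugacy classes of basins, whose preimages were shown to be connected in \cite[Corollary 1.2]{DP1}, and to the bundles over tori described in \cite{DP3}. Part (3) identifies the base of the cone structure on $\cB_d$ found in \cite{DP2}.

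\subsection{Cells of polynomials and sketch proof of Theorem \ref{main}}
For $f\in\cP_d$, let $B(f,t)$ be the set of $g\in\cP_d$ such that $g|X_t(g)$ is conjugate to $f|X_t(f)$ by a conformal map tangent to the identity at infinity. These sets come from \cite{DP1}; as $t\to0$ they decrease to the fiber of $\tilde\pi$ through $f$. If $t>0$ is a regular value of $G_f$, let $L(f,t)$ be the set of $g\in B(f,t)$ with no critical point at height exactly $t$.

\begin{theorem}\label{cells}
Let $t>0$ be a regular value of $G_f$, and suppose $f$ has $k$ critical points below height $t$, counted with multiplicity. Then $L(f,t)$ is a $k$-dimensional complex submanifold of $\cP_d$, diffeomorphic to $\R^{2k}$. It has a neighborhood which is a trivial smooth bundle with fibers of the form $L(g,t)$.
\end{theorem}

To see that $L(f,t)$ is a manifold, we attach disks to $X_t(g)$ and encode the dynamics above height $t$ in a single polynomial of large degree. This defines a holomorphic map of constant rank whose fibers are the sets $L(g,t)$.

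Suppose next that the level curves at heights $t$ and $dt$ lie in annuli of large modulus. By solving a linear equation we construct a holomorphic vector field on $L(f,t)$ which pushes down all critical points lying just below height $t$. Its flow must contract each component of $L(f,t)$ to a zero of the field. Rigidity in the shift locus shows that there is only one zero, so $L(f,t)$ is a cell.

Large moduli can always be arranged by stretching. Stretching is not continuous on $\cP_d$ (see \cite{Na}), so we cannot use it directly to transport topological information. However, each of its orbits is smooth. This is enough to show that the stretched copies of $L(f,t)$ form a smooth family, which turns out to be a fiber bundle.

Finally, Theorem \ref{cells} lets us squeeze the fibers of $\tilde\pi$ to small diameter inside the cells $L(g,t)$. An infinite composition of such squeezings gives Theorem \ref{main}.

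\subsection{Sharpness and other remarks}
The homeomorphisms $\theta_s$ can agree with $\pi$ on any closed subset of $\cM_d$ contained in the shift locus. They cannot do so on the whole shift locus, which is dense in $\cB_d$ \cite{DP1} but not in $\cM_d$. Nor can the fibers in Theorem \ref{cellular} be expected to be cells, or even absolute retracts, since $\cC_3$ is not locally connected \cite{La}.

Several of our tools are borrowed. Stretching toward infinity, where parameter space is easier to describe, is the method of Branner and Hubbard \cite{BH1}. Capping off a piece of the basin to obtain a polynomial is modeled on \cite[\S4]{DP1}. The equation $v=\xi\circ g-g'\xi$ for tangent vectors, and its solution by quasiconformal vector fields, are standard; see Lyubich \cite{Ly}, and the recent work of Lin, Shen and Wang \cite{LSW}. Those papers show that hybrid classes are locally submanifolds. There the dynamics on the filled Julia set is held fixed, whereas here it is the part that varies. Lemma \ref{contract} is a variant of the classical fixed point theorems for holomorphic maps with relatively compact image (compare \cite{EH}), and Lemma \ref{fibration} is a variant of Ehresmann's theorem. The limiting argument in \S\ref{sec:shrink} is Bing's shrinking method \cite{Bi1,Da}.

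\subsection{Outline}
Section \ref{sec:background} contains notation and background. In section \ref{sec:leaves} we show that $L(f,t)$ is a complex manifold. The contracting vector field is constructed in section \ref{sec:field}. Theorems \ref{cells} and \ref{cellular} are proved in section \ref{sec:cells}, and Theorem \ref{main} and its corollary in section \ref{sec:shrink}.


\bigskip\section{Polynomials and truncated basins}\label{sec:background}

In this section we fix notation and collect the elementary properties of the sets $B(f,t)$. Differentials are denoted by $D$. Critical points are counted with multiplicity, and distances in $\cP_d$ are Euclidean distances between coefficient vectors.

\subsection{Heights and B\"ottcher coordinates}
The following facts can be found in \cite[Ch.~I]{BH1} and \cite[\S2]{DP1}. The function $G_f(z)$ is continuous on $\cP_d\times\C$, pluriharmonic where positive, and satisfies $G_f\circ f=d\cdot G_f$. The function $M$ is continuous and proper on $\cP_d$. The B\"ottcher coordinate
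$$\phi_f:\{G_f>M(f)\}\to\{|w|>e^{M(f)}\},\qquad \phi_f(z)=z+O(1/z),$$
is a conformal isomorphism, holomorphic in $(f,z)$, with $\phi_f\circ f=(\phi_f)^d$ and $\log|\phi_f|=G_f$. By the maximum principle, $X_t(f)$ is connected for all $t\geq0$. The {\em critical heights} of $f$ are the values of $G_f$ at the critical points of $f$. As an unordered list, they vary continuously with $f$.

\subsection{Conjugacy above a height}
For $t\geq0$, write $f\sim_t g$ if the germ $\phi_g^{-1}\circ\phi_f$ extends to a conformal isomorphism $\psi:X_t(f)\to X_t(g)$. Then $\psi$ conjugates $f$ to $g$ and preserves heights, so $f$ and $g$ have the same critical heights in $(t,\infty)$. By uniqueness of the B\"ottcher coordinate, the equivalence class of $f$ is the set $B(f,t)$ of the introduction. We have
$$B(f,t)=\bigcap_{s>t}B(f,s),\qquad \tilde\cB_d=\cP_d/\!\sim_0 .$$
For $K\subset\cP_d$, put $B(K,t)=\bigcup_{f\in K}B(f,t)$.

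\begin{lemma}\label{closed}
Suppose $f_n\to f$, $t_n\to t$, and $g_n\in B(f_n,t_n)$. Then a subsequence of $(g_n)$ converges to a point of $B(f,t)$. In particular, if $K$ is compact then so is $B(K,t)$, and any neighborhood of $B(K,t)$ contains $B(K,s)$ for some $s>t$.
\end{lemma}

\begin{proof}
Since $M(g_n)\leq\max\{t_n,M(f_n)\}$, we may assume $g_n\to g$. The conjugacies $\psi_n$ are eventually defined on any compact subset of $X_t(f)$, and they are locally bounded because they preserve heights. They converge near infinity to $\phi_g^{-1}\circ\phi_f$. By Vitali's theorem they converge to a height-preserving holomorphic map $X_t(f)\to X_t(g)$. The same argument applied to $\psi_n^{-1}$ supplies an inverse.
\end{proof}

\subsection{Regular heights}\label{regular}
A height $t>0$ is {\em regular} for $f$ if it is a regular value of $G_f$; equivalently, none of $t,dt,d^2t,\ldots$ is a critical height. This is an open condition on $(f,t)$, and the irregular heights of $f$ are discrete in $(0,\infty)$. Let $\Omega_t\subset\cP_d$ be the set of polynomials for which $t$ is regular. For $f\in\Omega_t$ we have $L(f,t)=B(f,t)\cap\Omega_t$, and
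\begin{equation}\label{inclusion}
B(f,s)\subset L(f,t)\qquad\mbox{for all } 0\leq s<t.
\end{equation}

If $t$ is regular, then $\{G_f<t\}$ is a finite union of Jordan domains with analytic boundaries and disjoint closures. If all heights in an open interval $I\ni s$ are regular, then each component $A$ of $G_f^{-1}(I)$ is an annulus. It has a conformal parameterization $\alpha$ by a round annulus such that
\begin{equation}\label{roundcoord}
G_f(\alpha(w))=s+m\log|w|,\qquad 0<m\leq1.
\end{equation}
Here $2\pi m$ is the flux of $G_f$ across $A$; the total flux across a level set is $2\pi$.

\begin{lemma}\label{extend}
If all heights in $[s,t]$ are regular for both $f$ and $g$, then $f\sim_s g$ if and only if $f\sim_t g$.
\end{lemma}

\begin{proof}
Use the coordinates (\ref{roundcoord}) on the components of $\{s<G_f<t+\eps\}$ and $\{s<G_g<t+\eps\}$, with $\eps$ small. On the parts above height $t$, a conjugacy $X_t(f)\to X_t(g)$ is given by rotations. It therefore extends over these annuli.
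\end{proof}

\subsection{Symmetries and stretching}\label{stretch}
Let $\Gamma_d$ be the finite group of maps $z\mapsto\omega z$ and $z\mapsto\omega\bar z$ with $\omega^{d-1}=1$. It acts on $\cP_d$ by conjugation, through real-linear isometries which are holomorphic or antiholomorphic. The action preserves critical heights and the relations $\sim_t$. Any conformal conjugacy between basins fixes infinity, and in B\"ottcher coordinates it is one of the rotations in $\Gamma_d$. Thus $\pi$ is the quotient of $\tilde\pi$ by the subgroup of rotations. {\em Throughout, $\Gamma$ is a fixed subgroup of $\Gamma_d$}, and $\Gamma_L$ denotes the stabilizer in $\Gamma$ of a set $L$.

For $\lambda>0$, the {\em stretch} of $f\in\cP_d$ is the polynomial $\lambda\cdot f=\sigma_f\circ f\circ\sigma_f^{-1}\in\cP_d$. Here $\sigma_f$ is the quasiconformal homeomorphism with Beltrami form $\frac{\lambda-1}{\lambda+1}\,\bar\partial G_f/\partial G_f$ on $X(f)$ and $0$ elsewhere, normalized to be $w\mapsto w|w|^{\lambda-1}$ in B\"ottcher coordinates. By \cite[Ch.~II]{BH1}, stretching is an action of the multiplicative group $(0,\infty)$, we have $G_{\lambda\cdot f}\circ\sigma_f=\lambda G_f$, and for fixed $f$ the path $\lambda\mapsto\lambda\cdot f$ is real-analytic. From the definition, stretching commutes with $\Gamma_d$. If $\psi$ realizes $f\sim_t g$, then $\sigma_g\circ\psi\circ\sigma_f^{-1}$ is conformal, so
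\begin{equation}\label{stretchrel}
f\sim_t g\iff\lambda\cdot f\sim_{\lambda t}\lambda\cdot g.
\end{equation}


\bigskip\section{Deformations which fix the top of the basin}\label{sec:leaves}

Here we show that the sets $L(f,t)$ are complex manifolds, compute their tangent spaces, and equip them with exhaustion functions.

\subsection{Tangent vectors}
A tangent vector to $\cP_d$ at $g$ is a polynomial $v$ of degree at most $d-2$. A dot will denote the derivative with respect to $g$ in the direction $v$. Near infinity, put $\xi_v=-\dot\phi_g/\phi_g'$. Differentiating B\"ottcher's equation gives
\begin{equation}\label{cohom}
v=\xi_v\circ g-g'\,\xi_v,\qquad \xi_v(z)=O(1/z).
\end{equation}
These conditions determine the holomorphic germ $\xi_v$. Indeed, if $\xi$ vanishes to order $p\geq1$ at infinity, then $\xi\circ g$ and $g'\xi$ have different orders there, namely $dp$ and $p-d+1$.

By (\ref{cohom}), $\xi_v$ extends meromorphically to $X(g)$. By analytic continuation, $\xi_v=-\dot F_g/F_g'$ wherever $F_g=\phi_g\circ g^n$ is defined. As $G_g=d^{-n}\log|F_g|$, it follows that
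\begin{equation}\label{Gdot}
\dot G_g=-DG_g(\xi_v)
\end{equation}
away from the poles of $\xi_v$. For $s>0$, let
$$T_s(g)=\{v:\xi_v\mbox{ is holomorphic on }X_s(g)\}.$$
Write $\cO_c$ for the ring of holomorphic germs at $c$.

\begin{lemma}\label{transverse}
The linear map
$$J_s:T_s(g)\to\bigoplus_c\cO_c/(g'),\qquad v\mapsto v-\xi_v\circ g,$$
is surjective, where $c$ runs over the distinct critical points of height $s$. The dimension of $T_s(g)$ is the number of critical points of height at most $s$.
\end{lemma}

\begin{proof}
Fix a critical point $c$ of height $s$ and a polynomial $u$. Let $\beta$ be a smooth function equal to $1$ near $c$, whose support lies in $\{s/\sqrt d<G_g<s\sqrt d\}$ and contains no other critical point. Put
$$\mu_0=u\,\beta_{\bar z}/g',\qquad \mu=\sum_{n\geq0}(g^n)^*\mu_0,$$
where $g^*\nu=(\nu\circ g)\,\overline{g'}/g'$. The terms have disjoint supports. So $\mu$ is bounded, has compact support in $\{G_g<s\sqrt d\}$, and satisfies $\mu-g^*\mu=\mu_0$. Its Cauchy transform is a continuous function $\eta$ with $\eta_{\bar z}=\mu$ as distributions and $\eta=O(1/z)$ at infinity. Set
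$$v=\eta\circ g-g'\eta+\beta u .$$
Away from the critical points, $v_{\bar z}=g'\cdot(g^*\mu-\mu+\mu_0)=0$. Being continuous and $O(z^{d-2})$, the function $v$ is a polynomial of degree at most $d-2$.

By uniqueness in (\ref{cohom}), $\xi_v=\eta$ above height $s\sqrt d$. Hence $\xi_v=\eta-\beta u/g'$ above height $s/\sqrt d$. So $v\in T_s(g)$. Near each critical point of height $s$, the function $\eta$ is meromorphic and continuous, hence holomorphic. Since $v-\xi_v\circ g=\beta u-g'\eta$ there, $J_s(v)$ is the class of $u$ at $c$ and is zero at the other points. Thus $J_s$ is onto.

By (\ref{cohom}), the last pole of any $\xi_v$ along a forward orbit in $X(g)$ is a critical point. So $v\in T_s(g)$ if and only if $\xi_v$ has no pole at a critical point of height greater than $s$. It follows that $\dim T_s(g)=d-1$ for $s\geq M(g)$, and that $T_{s'}(g)=\ker J_s$ if $0<s'<s$ and there is no critical height in $(s',s)$. Descending through the critical heights gives the dimension formula.
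\end{proof}

\subsection{Capping off the basin}
Fix $t>0$ and $n\geq1$, and let $\Omega_{t,n}=\Omega_t\cap\{M<d^nt\}$. These open sets exhaust $\Omega_t$, and each is a union of sets $L(f,t)$. For $g\in\Omega_{t,n}$, consider the proper map
$$F_g=\phi_g\circ g^n:X_t(g)\to\{|w|>e^{d^nt}\}.$$
For small $\eps$, it restricts on the $i$th component of $\{t<G_g<t+\eps\}$ to a covering of a round annulus, of some degree $e_i$. Use the conformal coordinate $w=F_g^{1/e_i}$ to attach a round disk along this component, and extend $F_g$ over the disk by $w^{e_i}$. With the point at infinity added, we obtain a compact Riemann surface of genus zero. Let $\zeta_g$ be its isomorphism to the Riemann sphere, normalized by $\zeta_g(z)=z+O(1/z)$. Then
$$\Psi(g)=F_g\circ\zeta_g^{-1}$$
is a monic centered polynomial of degree $d^n$.

\begin{prop}\label{leaves}
The map $\Psi:\Omega_{t,n}\to\cP_{d^n}$ is holomorphic, its fibers are the sets $L(g,t)$, and $\ker D\Psi(g)=T_t(g)$. Consequently:
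\begin{enumerate}
\item every point of $\Omega_t$ has a neighborhood $O$ with a holomorphic submersion whose fibers are the sets $O\cap L(g,t)$;
\item $L(f,t)$ is a complex submanifold with tangent space $T_t(g)$ at $g$, and its dimension is the number of critical points below height $t$;
\item the conjugacy $\psi_g:X_t(f)\to X_t(g)$ depends holomorphically on $g\in L(f,t)$.
\end{enumerate}
\end{prop}

\begin{proof}
Locally in $g$, the attaching maps can be chosen holomorphic in $(g,z)$. The capped surfaces are therefore the fibers of a proper holomorphic submersion. Such a family is locally holomorphically trivial when all its fibers are isomorphic \cite{FG}. Hence $\zeta_g$ and $\Psi(g)$ depend holomorphically on $g$.

We have $\zeta_g(X_t(g))=\{|\Psi(g)|>e^{d^nt}\}$. If $\Psi(f)=\Psi(g)$, then $\psi_g=\zeta_g^{-1}\circ\zeta_f$ is an isomorphism $X_t(f)\to X_t(g)$ with $F_g\circ\psi_g=F_f$. It is tangent to the identity, so taking $d^n$th roots gives $\phi_g\circ\psi_g=\phi_f$ near infinity. Thus $f\sim_tg$. Conversely, a map realizing $f\sim_t g$ pulls $F_g$ back to $F_f$. It is a rotation in each coordinate $w$, so it extends over the disks, and $\Psi(f)=\Psi(g)$.

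Write $R=\Psi(g)$. Differentiating $F_g=R\circ\zeta_g$ gives
$$-\zeta_g'\,\xi_v=\dot\zeta_g+(\dot R/R')\circ\zeta_g\qquad\mbox{on }X_t(g).$$
So $v\in T_t(g)$ if and only if $\dot R/R'$ has no pole in $\zeta_g(X_t(g))$. Any other critical point of $R$ is the center of an attached disk. These centers are zeros of $R$ which move holomorphically with constant multiplicity, so they are never poles of $\dot R/R'$. Since $\deg\dot R<\deg R'$, we conclude that $v\in T_t(g)$ if and only if $\dot R=0$.

By Lemma \ref{transverse}, the rank of $\Psi$ is locally constant. The constant rank theorem gives (1) and (2), and the formula for $\psi_g$ gives (3).
\end{proof}

\subsection{An exhaustion function}\label{exhaustion}
Given $a\in(t/d,t)$, choose a smooth function $\chi:[0,t)\to[0,\infty)$ which vanishes on $[0,a]$, has positive derivative on $(a,t)$, and tends to infinity at $t$. Define a $\Gamma$-invariant function on $\Omega_t$ by
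$$\rho(g)=\sum_{g'(c)=0,\ G_g(c)<t}\chi(G_g(c)).$$

\begin{lemma}\label{rho}
The function $\rho$ is of class $C^1$. For $v\in T_t(g)$,
\begin{equation}\label{Drho}
D\rho(v)=\frac1d\sum_c\chi'(G_g(c))\;DG_g|_{g(c)}\big(v(c)-\xi_v(g(c))\big),
\end{equation}
the sum being over critical points with heights in $(a,t)$. If $\rho(g)>0$ and all heights in $[da,dt]$ are regular for $g$, then $D\rho$ is not identically zero on $T_t(g)$.
\end{lemma}

\begin{proof}
Only critical points of positive height matter. Let $c$ be one, of multiplicity $m$. For small $v$, the $m$ critical points $c'$ of $g+v$ near $c$ satisfy $|c'-c|=O(\|v\|^{1/m})$. Since $G_g=d^{-1}G_g\circ g$, we have $G_g(c')-G_g(c)=O(|c'-c|^{m+1})=o(\|v\|)$. Therefore
$$G_{g+v}(c')=G_g(c)+\dot G_g(c)+o(\|v\|).$$
So $\rho$ is differentiable, with $D\rho(v)=\sum\chi'(G_g(c))\,\dot G_g(c)$, and this expression is continuous in $g$. Differentiating $d\cdot G_g=G_g\circ g$ with respect to $g$ and applying (\ref{Gdot}) at the point $g(c)\in X_t(g)$ gives (\ref{Drho}).

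For the last statement, let $s$ be the least critical height in $(a,t)$, attained at $c_0$. Since $ds$ is regular, there is $u\in\C$ with $DG_g|_{g(c_0)}(u)\neq0$. By Lemma \ref{transverse}, there is $v\in T_s(g)\subset T_t(g)$ such that $J_s(v)$ is $u$ at $c_0$ and zero elsewhere. At a critical point $c$ above height $s$, equation (\ref{cohom}) gives $v(c)=\xi_v(g(c))$. So only $c_0$ contributes to (\ref{Drho}), and $D\rho(v)\neq0$.
\end{proof}

The next lemma shows that $\rho$ is proper on each $L(f,t)$, and that this remains true in families.

\begin{lemma}\label{proper}
Suppose $f_n\to f\in\Omega_t$, $t_n\to t$, and $g_n\in B(f_n,t_n)$. If there is $b<t$ such that no $g_n$ has a critical height in $(b,t_n]$, then a subsequence of $(g_n)$ converges to a point of $L(f,t)$.
\end{lemma}

\begin{proof}
The critical heights of $g_n$ above $t_n$ are critical heights of $f_n$, so they stay away from $t$ for large $n$. The others are at most $b$. Hence the limit provided by Lemma \ref{closed} has no critical point at height $t$.
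\end{proof}


\bigskip\section{A contracting vector field}\label{sec:field}

In this section we prove that $L(f,t)$ is a cell, provided that $t$ and $dt$ lie in long intervals of regular heights.

\subsection{Long annuli}
We use the familiar fact that the middle of a long annulus in the plane is nearly round.

\begin{lemma}\label{round}
For each $\eps>0$ there is $\delta>1$ with the following property. Let $\alpha$ be a univalent map to $\C$ from a round annulus about $0$ containing $\{e^{-\delta}<|w|<e^\delta\}$, sending circles about $0$ to curves of the same orientation. Let $x$ be a point of the bounded complementary component $C$ of its image, and put $b=\alpha(1)-x$. Then $C\subset\{|z-x|\leq\eps|b|\}$, and for $1/2\leq|w|\leq2$,
$$|\alpha(w)-x-bw|\leq\eps|b|,\qquad|\alpha'(w)-b|\leq\eps|b|.$$
\end{lemma}

\begin{proof}
The maps $(\alpha-x)/b$ are univalent, omit $0$ and fix $1$, so by Koebe's theorem they are locally bounded. Any limit as $\delta\to\infty$ is a map $\C^*\to\C^*$ which fixes $1$ and has winding number one. It is nonconstant, hence univalent, hence the identity. The estimates follow, since $C$ is enclosed by the image of $\{|w|=\eps/2\}$.
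\end{proof}

We call $|b|$ the {\em radius} of the annulus, with respect to the {\em center} $x$.

\subsection{Construction of the vector field}

\begin{prop}\label{field}
For each $N\geq1$ there is $\delta>0$ with the following property. Suppose $\{G_f<t\}$ has $N$ components, $t+2\delta<dt-\delta$, and all heights in
$$[t,\,t+2\delta]\cup[dt-\delta,\,dt+\delta]$$
are regular for $f$. Define $\rho$ as in \S\ref{exhaustion}, with $a$ sufficiently close to $t$. Then there is a holomorphic vector field $Z$ on $L(f,t)$ such that
\begin{enumerate}
\item $D\rho(Z)<0$ wherever $\rho>0$, and
\item $Z$ has at most one zero.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $0<\eps\leq1/100$ with $128N\eps^2\leq1/11$, and take $\delta$ from Lemma \ref{round}. Let $g\in L=L(f,t)$.

\medskip\noindent{\em The geometry.}
Let $U_1,\ldots,U_N$ be the components of $\{G_g<t+\delta\}$, and let $A_i$ be the component of $\{t<G_g<t+2\delta\}$ containing $\partial U_i$. Let $V_1,V_2,\ldots$ be the components of $\{G_g<dt\}$. We label these sets consistently over $L$, by applying $\psi_g$ to their boundaries. The heights in $[dt,dt+2d\delta]$ are regular, so the disk $g(U_i)$ contains exactly one of the $V_j$; call it $V_{j(i)}$. For $f$, choose a point $x_j\in V_j$ at height $dt-\delta$ for each $j$. Transport these points to $g$ by $\psi_g$, so that they depend holomorphically on $g$.

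We apply Lemma \ref{round} three times, always with the parameterization (\ref{roundcoord}) in which the unit circle is at the middle height.

First, let $\alpha_j$ parameterize the component of $\{dt-\delta<G_g<dt+\delta\}$ containing $\partial V_j$, so that $G_g(\alpha_j(w))=dt+m_j\log|w|$. The numbers $m_j$ do not depend on $g\in L$. Let $R_j$ be the radius with respect to the center $x_j$, and let $Q_j$ be the exterior of the curve $\alpha_j(\{|w|=1/2\})$. Second, let $r_i$ be the radius of $A_i$ with respect to any center. Then $\partial U_i$ has length at most $4\pi r_i$. If $U_i\subset V_l$, then $U_i$ lies within $\eps R_l$ of $x_l$, so
\begin{equation}\label{small}
r_i\leq2\eps R_l,\qquad\operatorname{dist}(U_i,Q_l)\geq R_l/4.
\end{equation}
Third, apply the lemma to $g(A_i)$ with center $x_j$, where $j=j(i)$. In the round coordinates, $g:A_i\to g(A_i)$ is a positive power map, up to rotation. Hence on $\partial U_i$ we have $|g-x_j|/|g'|\leq(1+\eps)^2(1-\eps)^{-1}r_i$. Also $|g-x_j|\geq R_j/2$ there, because $g(\partial U_i)$ lies outside $V_j$. Thus
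\begin{equation}\label{pullback}
\frac{|g-x_j|}{|g'|}\leq2r_i\quad\mbox{and}\quad\frac{R_j}{|g'|}\leq4r_i\qquad\mbox{on }\partial U_i.
\end{equation}

\medskip\noindent{\em A linear equation.}
Consider the Banach space of tuples $\eta=(\eta_j)$, where $\eta_j$ is a bounded holomorphic function on $Q_j$ vanishing at infinity, with the norm $\|\eta\|=\max_j\sup|\eta_j|/R_j$. Given $\eta$, define on $A_i$ the holomorphic function
$$h_i=\frac{\eta_j\circ g+g-x_j}{g'},\qquad j=j(i),$$
and outside $\overline U_i$ its Cauchy integral
$$\xi_i(z)=\frac1{2\pi\mathrm{i}}\int_{\partial U_i}\frac{h_i(y)}{z-y}\,dy .$$
By moving the contour, $\xi_i$ extends holomorphically over $A_i$. It vanishes at infinity, and $h_i-\xi_i$ extends holomorphically over $U_i$. Define an affine operator $S$ by
$$S(\eta)_l=\sum_{U_i\subset V_l}\xi_i .$$
By (\ref{small}), a function bounded by $4r_i$ on $\partial U_i\subset V_l$ has Cauchy integral bounded on $Q_l$ by
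$$\frac{1}{2\pi}\cdot4\pi r_i\cdot4r_i\cdot\frac4{R_l}\leq128\,\eps^2R_l .$$
By (\ref{pullback}), both the constant term and the linear part of $S$ have norm at most $128N\eps^2\leq1/11$. So $S$ has a unique fixed point. From now on $\eta$ denotes this fixed point; it satisfies $\|\eta\|\leq1/10$.

\medskip\noindent{\em The tangent vector.}
The function $\xi=\sum_i\xi_i$ is holomorphic on $X_t(g)$. The equation $\eta=S(\eta)$ extends each $\eta_l$ over $X_t(g)$, and $\xi=\sum_l\eta_l$. Put $v=\xi\circ g-g'\xi$ on $X_t(g)$.

For $j=j(i)$, the function $\eta_j^*=\sum_{l\neq j}\eta_l$ is holomorphic on $g(U_i)$. On $A_i$ we have
\begin{equation}\label{vformula}
v=\eta_j^*\circ g-(g-x_j)+g'\cdot(h_i-\xi).
\end{equation}
Every term on the right extends holomorphically over $U_i$, since $h_i-\xi_i$ and the $\xi_{i'}$ with $i'\neq i$ do. Thus $v$ extends to an entire function. It is $O(z^{d-2})$, so it is a tangent vector to $\cP_d$. By uniqueness in (\ref{cohom}), $\xi_v=\xi$. Hence $v\in T_t(g)$ is tangent to $L$, and we set $Z(g)=v$.

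The iterates $S^n(0)$ are holomorphic in $(g,z)$, by induction on $n$, because the contours of integration may be kept fixed when $g$ varies slightly. Near $z=\infty$ they converge to $\eta$, locally uniformly in $g$. Therefore $Z$ is holomorphic.

\medskip\noindent{\em Proof of (1).}
Choose $a<t$ with $da\geq dt-m_j\log2$ for all $j$. Let $c\in U_i$ be a critical point with height in $(a,t)$, and let $j=j(i)$. Then $y=g(c)$ equals $\alpha_j(w)$ for some $w$ with $1/2<|w|<1$. By (\ref{vformula}), $v(c)-\xi(y)=-(y-x_j+\eta_j(y))$. Hence
$$DG_g|_y\big(v(c)-\xi(y)\big)=-m_j\Re\frac{y-x_j+\eta_j(y)}{w\,\alpha_j'(w)}.$$
Let $b=\alpha_j(1)-x_j$, so $|b|=R_j$. The numerator differs from $bw$ by at most $(\eps+1/10)R_j<|bw|/4$, and the denominator differs from $bw$ by at most $\eps|bw|$. So the real part is positive, and every term of (\ref{Drho}) is negative.

\medskip\noindent{\em Proof of (2).}
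Suppose $Z(g)=0$. Then $\xi=\xi_v=0$, so $\eta_j=-\eta_j^*$ extends holomorphically over $V_j$. By Liouville's theorem every $\eta_j$ vanishes. Now (\ref{vformula}) shows that $g(c)=x_{j(i)}$ for every critical point $c\in U_i$. So $g$ lies in the shift locus, and each $g:U_i\to g(U_i)$ is a cyclic covering, unbranched away from $x_{j(i)}$.

Let $g_1$ and $g_2$ be zeros of $Z$, and let $\psi:X_t(g_1)\to X_t(g_2)$ be the conjugacy. It matches up the points $x_j$, which lie in $Y=\{G_{g_1}\geq t+\delta\}$. Choose a quasiconformal homeomorphism $\psi_0$ of $\C$ equal to $\psi$ on $Y$. Given $\psi_n$ equal to $\psi$ on $Y$, define $\psi_{n+1}$ to be $\psi$ on $Y$, and on each $U_i$ to be the lift of $\psi_n$ through the cyclic coverings which agrees with $\psi$ on $\partial U_i$. Then $g_2\circ\psi_{n+1}=\psi_n\circ g_1$. The maps $\psi_n$ are thus uniformly quasiconformal, and $\psi_n$ is conformal above height $d^{-n}(t+\delta)$.

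A subsequential limit is quasiconformal, conformal on $X(g_1)$, and equal to $\psi=z+O(1/z)$ near infinity. Since all critical points of $g_1$ escape, $\C\setminus X(g_1)$ is the Julia set of a hyperbolic map, and so has zero area \cite[Ch.~3]{Mc}. The limit is therefore the identity, and $g_1=g_2$.
\end{proof}

\subsection{Contracting flows}
We write $Z^u$ for the time $u$ map of a vector field $Z$, with $u$ real.

\begin{lemma}\label{contract}
Let $L$ be a connected complex submanifold of an open subset of $\C^n$, let $\rho:L\to[0,\infty)$ be a proper $C^1$ function, and let $Z$ be a holomorphic vector field on $L$ with $D\rho(Z)<0$ wherever $\rho>0$. Then all forward orbits converge to a single zero $x$ of $Z$, and the eigenvalues of $DZ(x)$ have negative real part.
\end{lemma}

\begin{proof}
The compact sublevel sets of $\rho$ are forward invariant. So the maps $Z^u$, $u\geq0$, are defined on all of $L$ and form a normal family of holomorphic self-maps. Any limit as $u\to\infty$ takes values in the compact set $\{\rho=0\}$.

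Choose times $u_m$ with $u_{m+1}-u_m\to\infty$ such that $Z^{u_m}$ converges to a map $P$. Let $Q$ be a subsequential limit of $Z^{u_{m+1}-u_m}$. Then $Q\circ P=P$. The fixed points of $Q$ form a compact analytic set in $\C^n$, which must be finite. As $L$ is connected, $P$ is a constant $x$. Since $P$ commutes with the flow, $x$ is a zero of $Z$. Moreover $\exp(u_mDZ(x))\to DP(x)=0$, which gives the claim on eigenvalues. So $x$ is a sink, and every orbit enters its basin.
\end{proof}

We say that $L=L(f,t)$ is a {\em linear cell} if it is $\Gamma_L$-equivariantly diffeomorphic to a Euclidean space on which $\Gamma_L$ acts orthogonally.

\begin{cor}\label{longcell}
Under the hypotheses of Proposition \ref{field}, $L(f,t)$ is a linear cell.
\end{cor}

\begin{proof}
By Lemma \ref{contract}, every component of $L=L(f,t)$ contains a zero of $Z$. So $L$ is connected. Now replace $Z$ by its average over $\Gamma_L$. The average is holomorphic, because conjugation by a holomorphic or antiholomorphic map takes holomorphic flows to holomorphic flows. It still decreases $\rho$, so Lemma \ref{contract} applies to it. Its sink $x$ is fixed by $\Gamma_L$.

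Orthogonal projection gives an equivariant chart $\kappa$ from a neighborhood of $x$ to the tangent space $T_xL$, with $\kappa(x)=0$. Give $T_xL$ the invariant Euclidean norm whose square is $\int_0^\infty\|e^{uDZ(x)}y\|^2du$. In the chart, $Z$ strictly decreases this norm on a punctured ball about $0$. By a radial convex interpolation inside that ball, change $Z$ to a smooth invariant field equal to $y\mapsto-y$ near $0$. Then multiply it by a positive invariant function, equal to $1$ near $x$, to make it complete. All orbits still converge to $x$. The formula $g\mapsto e^u\kappa(Z^u(g))$, which is independent of $u$ for $u$ large, defines an equivariant diffeomorphism $L\to T_xL$.
\end{proof}


\bigskip\section{Cells in the space of polynomials}\label{sec:cells}

We now remove the hypothesis on moduli, describe a neighborhood of $L(f,t)$, and deduce Theorems \ref{cells} and \ref{cellular}.

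\subsection{A fibration lemma}

\begin{lemma}\label{fibration}
Let a finite group act smoothly on a manifold $E$ and orthogonally on an open Euclidean ball $\Delta$ centered at $0$. Let $p:E\to\Delta$ be an equivariant submersion, and let $\rho:E\to[0,\infty)$ be an invariant $C^1$ function. Suppose that $(p,\rho):E\to\Delta\times[0,\infty)$ is proper, and that $D\rho$ is not identically zero on $\ker Dp$ at any point where $\rho>0$. Then $E$ is equivariantly diffeomorphic, over $\Delta$, to $\Delta\times p^{-1}(0)$.
\end{lemma}

\begin{proof}
Where $\rho=0$ we have $D\rho=0$. So at every point, $Dp$ has a right inverse $\sigma$ with $D\rho\circ\sigma=0$. The weaker condition $\|D\rho\circ\sigma\|<1$ is open, convex and invariant. Using a partition of unity and averaging, we find a smooth invariant field of right inverses which satisfies it. Along a lift of a segment of $\Delta$ by this connection, $\rho$ changes by at most the length of the segment. By properness, such lifts exist over the entire segment. Parallel transport along the radii of $\Delta$ gives the diffeomorphism.
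\end{proof}

\subsection{Transport along stretching rays}

\begin{prop}\label{allcells}
For every $t>0$ and $f\in\Omega_t$, the manifold $L(f,t)$ is a linear cell.
\end{prop}

\begin{proof}
Put $L_\lambda=L(\lambda\cdot f,\lambda t)$. By (\ref{stretchrel}), all the $L_\lambda$ have the same stabilizer. Stretching multiplies regular heights by $\lambda$, and the number of components of $\{G_{\lambda\cdot f}<\lambda t\}$ is independent of $\lambda$. So the pair $(\lambda\cdot f,\lambda t)$ satisfies the hypotheses of Proposition \ref{field} for large $\lambda$, and then $L_\lambda$ is a linear cell. It suffices to check that Lemma \ref{fibration} applies to the projection of
$$E=\{(\lambda,g)\in(0,\infty)\times\cP_d:g\in L_\lambda\}$$
to $(0,\infty)$, which we identify with a one-dimensional ball with trivial action.

Fix $(\lambda_0,g_0)\in E$. The path $g_\lambda=(\lambda/\lambda_0)\cdot g_0$ is smooth, and $g_\lambda\in L_\lambda$. Let $P$ be the submersion near $g_0$ given by Proposition \ref{leaves}(1) at height $\lambda_0t$. All heights near $\lambda_0t$ are regular for all polynomials near $g_0$. By Lemma \ref{extend}, for $(\lambda,g)$ near $(\lambda_0,g_0)$ we have
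$$(\lambda,g)\in E\iff g\sim_{\lambda t}g_\lambda\iff g\sim_{\lambda_0t}g_\lambda\iff P(g)=P(g_\lambda).$$
Therefore $E$ is a smooth submanifold, and $\lambda$ is a submersion on it.

Choose $a\in(t/d,t)$ so that all heights in $[da,dt]$ are regular for $f$. Take $\chi$ as in \S\ref{exhaustion}, and put
$$\rho(\lambda,g)=\sum_{g'(c)=0,\ G_g(c)<\lambda t}\chi\big(G_g(c)/\lambda\big).$$
This function is $C^1$, by the computation in Lemma \ref{rho}. The heights in $[\lambda da,\lambda dt]$ exceed $\lambda t$, so they are regular for every $g\in L_\lambda$. By Lemma \ref{rho}, the restriction of $\rho$ to $L_\lambda$ has no critical point where it is positive. Finally, $(\lambda,\rho)$ is proper by Lemma \ref{proper}.
\end{proof}

\subsection{Product neighborhoods}
Let $L=L(f,t)$. A {\em box of height $t$} around $L$ is an open $\Gamma_L$-invariant set $E\subset\Omega_t$ with an equivariant diffeomorphism $E\simeq\Delta\times T$, such that:
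\begin{itemize}
\item $\Delta$ is an open ball and $T$ is a Euclidean space, both with orthogonal actions of $\Gamma_L$;
\item each slice $\{x\}\times T$ is a set $L(g,t)$, and $\{0\}\times T=L$;
\item $\gamma E\cap E=\emptyset$ for all $\gamma\in\Gamma\setminus\Gamma_L$.
\end{itemize}
Either factor may be a point.

\begin{prop}\label{box}
If $f\in\Omega_t$, then every neighborhood $\cN$ of $B(f,t)$ contains a box around $L(f,t)$.
\end{prop}

\begin{proof}
By Proposition \ref{allcells}, $\Gamma_L$ fixes a point $f_0\in L$. Choose $n$ with $L\subset\Omega_{t,n}$. Let $\Delta\subset\Omega_{t,n}$ be a ball about $f_0$ in the affine subspace orthogonal to $L$ at $f_0$. If $\Delta$ is small, then by Proposition \ref{leaves} the map $\Psi|\Delta$ is an embedding and $\Delta$ is transverse to the fibers of $\Psi$. Put
$$E=\bigcup_{g\in\Delta}L(g,t).$$
The sets $L(g,t)$ are connected by Proposition \ref{allcells}, so they are the leaves of a foliation. The union of the leaves through a transversal is open; thus $E$ is open. By Lemma \ref{closed}, after shrinking $\Delta$ we have $E\subset\cN$. By the same lemma we may assume that $E$ is disjoint from $\gamma\Delta$, and hence from $\gamma E$, for each $\gamma\notin\Gamma_L$.

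The map $p=(\Psi|\Delta)^{-1}\circ\Psi:E\to\Delta$ is a submersion. It sends $g$ to the unique point of $\Delta\cap L(g,t)$, so it is equivariant. Choose $a$ close to $t$, and shrink $\Delta$ again, so that the heights in $[da,dt]$ are regular for all $g\in\Delta$. They are then regular for all $g\in E$. Lemmas \ref{rho} and \ref{proper} show that $p$ and $\rho$ satisfy the hypotheses of Lemma \ref{fibration}. So $E\simeq\Delta\times L$, and $L$ is a linear cell.
\end{proof}

Theorem \ref{cells} is contained in Propositions \ref{leaves}, \ref{allcells} and \ref{box}.

\subsection{Proof of Theorem \ref{cellular}}\label{cellularproof}
We show more generally that $B(f,t)$ is cellular for all $f\in\cP_d$ and $t\geq0$. Let $\cN$ be an open neighborhood of $B(f,t)$. By Lemma \ref{closed} there is a regular height $s>t$ with $B(f,s)\subset\cN$. Take a box $\Delta\times T\subset\cN$ around $L=L(f,s)$. By (\ref{inclusion}), $B(f,t)$ is a compact subset of $\{0\}\times T$. It therefore lies in the interior of a product $C$ of closed balls about the origins of $\Delta$ and $T$. The set $C$ is homeomorphic to a closed ball, which proves cellularity.

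Now take $\Gamma$ to be the group of rotations. The fiber of $\pi$ through the class of $f$ is the image of $B(f,0)$ in $\cM_d$. The images of the sets $C$ form a neighborhood basis for it. Each such image is homeomorphic to $C/\Gamma_L$, which contracts radially to a point. So the fiber is cell-like.\qed


\bigskip\section{Proof that $\pi$ is a limit of homeomorphisms}\label{sec:shrink}

We will deduce Theorem \ref{main} from the following statement, which applies to truncated basins as well.

\begin{theorem}\label{general}
Fix $t\geq0$. Let $W\subset\cP_d$ be open and $\Gamma$-invariant, with $B(W,t)=W$. Let $A$ be a $\Gamma$-invariant, relatively closed subset of $W$ such that $B(f,t)=\{f\}$ for all $f\in A$. Then there is a continuous family of $\Gamma$-equivariant maps to the quotient space,
$$\Theta_s:W\to W/\!\sim_t,\qquad0\leq s\leq1,$$
such that $\Theta_0$ is the projection and, for each $s>0$:
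\begin{enumerate}
\item $\Theta_s$ is a homeomorphism;
\item the class $\Theta_s(f)$ is contained in $B(f,t+s)$ for all $f\in W$;
\item $\Theta_s=\Theta_0$ on $A$.
\end{enumerate}
\end{theorem}

\subsection{Squeezing the fibers}
For $\tau>0$, a {\em $\tau$-isotopy} is a compactly supported isotopy $h^u$, $0\leq u\leq1$, of $\Gamma$-equivariant diffeomorphisms of $\cP_d$, such that $h^0=\id$ and $h^u(g)\sim_\tau g$ for all $g$ and $u$. Each $h^u$ maps $B(g,s)$ onto itself whenever $s\geq\tau$.

\begin{lemma}\label{squeeze}
Let $0\leq t<\tau$ and $\eps>0$. Let $K\subset\cP_d$ be compact, and let $\cN$ be a $\Gamma$-invariant open neighborhood of $B(K,t)$. Then there are a $\tau$-isotopy $h^u$ supported in $\cN$ and a height $\tau'\in(t,\tau)$ such that
$$\diam h^1(B(g,\tau'))<\eps\qquad\mbox{for all }g\in K.$$
\end{lemma}

\begin{proof}
For each $f\in K$, choose a height $t_f\in(t,\tau)$ which is regular for $f$ and satisfies $B(f,t_f)\subset\cN$. We may take these heights pairwise distinct. Indeed, the admissible values of $t_f$ include an open interval, so we can choose them in distinct cosets of $\Q$ in $\R$. By Proposition \ref{box}, there is a box in $\cN$ around each $L(f,t_f)$.

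Finitely many of these boxes $E_1,\ldots,E_m$ cover $K$. Number them so that their heights satisfy $t_1>\cdots>t_m$, and choose $\tau'=t_{m+1}\in(t,t_m)$. Write $K=K_1\cup\cdots\cup K_m$ with $K_j\subset E_j$ compact. By Lemma \ref{closed} and (\ref{inclusion}), $B(K_j,t_{j+1})$ is a compact subset of $E_j\simeq\Delta_j\times T_j$.

Let $\beta_j$ be a smooth invariant function with compact support in $E_j$, equal to $1$ on a product of closed balls about the origins which contains $B(K_j,t_{j+1})$. Define a vector field on $E_j$ by
$$Y_j(x,y)=\beta_j(x,y)\,(0,-y).$$
Extend it equivariantly to the translates of $E_j$, and by zero elsewhere. Its flow moves each polynomial within its $\sim_{t_j}$ class. Moreover, $\diam Y_j^u(B(g,t_{j+1}))\to0$ as $u\to\infty$, uniformly for $g\in K_j$.

Compactly supported diffeomorphisms are uniformly continuous. So we can choose times $u_1,\ldots,u_m$, in this order, such that
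$$\diam\; Y_1^{u_1}\circ\cdots\circ Y_j^{u_j}\big(B(g,t_{j+1})\big)<\eps\qquad\mbox{for all }g\in K_j.$$
Put $h^u=Y_1^{uu_1}\circ\cdots\circ Y_m^{uu_m}$. The flows of $Y_{j+1},\ldots,Y_m$ preserve the set $B(g,t_{j+1})$, which contains $B(g,\tau')$. Hence $\diam h^1(B(g,\tau'))<\eps$ for $g\in K_j$.
\end{proof}

\subsection{Proof of Theorem \ref{general}}
By Lemma \ref{closed}, we can exhaust $W$ by compact $\Gamma$-invariant sets $K_1,K_2,\ldots$ with $B(K_n,t)=K_n\subset\operatorname{int}K_{n+1}$. We construct heights $\tau_1>\tau_2>\cdots>t$ and $\tau_n$-isotopies $h_n^u$ with the following properties, where $H_0=\id$ and $H_n=h_1^1\circ\cdots\circ h_n^1$:
\begin{itemize}
\item[(i)] $\tau_n\leq t+1/n$ and $B(K_n,\tau_n)\subset K_{n+1}$;
\item[(ii)] $h_n^u$ is supported in $K_{n+1}\setminus A$;
\item[(iii)] $\diam H_n(B(f,\tau_{n+1}))<1/n$ for all $f\in K_n$.
\end{itemize}

Start with any $\tau_1>t$ satisfying (i). Suppose $\tau_n$ and $H_{n-1}$ are given. Choose $\eps>0$ so that $H_{n-1}$ takes sets of diameter less than $\eps$ to sets of diameter less than $1/n$. By Lemma \ref{closed} and the hypothesis on $A$, there are $\tau\in(t,\tau_n)$ and an open set $O\supset A\cap K_n$ such that $\diam B(f,\tau)<\eps$ for all $f\in O$. Apply Lemma \ref{squeeze} with $K=K_n\setminus O$ and $\cN=(\operatorname{int}K_{n+1})\setminus A$, obtaining $h_n^u$ and $\tau'$. Then $h_n^1(B(f,\tau'))$ has diameter less than $\eps$ for $f\in K$. The same is true for $f\in O$, since this set lies in $B(f,\tau)$. Any $\tau_{n+1}\in(t,\tau']$ satisfying (i) completes the inductive step.

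For real $r\in[n-1,n]$, put $H_r=H_{n-1}\circ h_n^{r-n+1}$. This is a continuous family of equivariant homeomorphisms of $\cP_d$ which preserve $W$ and fix $A$ pointwise. For all $f$,
\begin{equation}\label{stable}
H_r(B(f,\tau_{n+1}))=H_n(B(f,\tau_{n+1}))\qquad\mbox{whenever }r\geq n.
\end{equation}
By (iii), as $r\to\infty$ the maps $H_r$ converge locally uniformly on $W$ to a continuous equivariant map $q$. The sets in (\ref{stable}) are compact, so
\begin{equation}\label{limit}
q(f)\in H_n(B(f,\tau_{n+1}))\qquad\mbox{for all }n\geq0.
\end{equation}
For large $n$ the right-hand side lies in $W$, by (i). Thus $q(W)\subset W$.

We claim that the fibers of $q$ are the classes of $\sim_t$. If $f\sim_tg$, then $q(f)=q(g)$ by (iii) and (\ref{limit}). If $q(f)=q(g)$, then (\ref{limit}) and the injectivity of $H_n$ give $f\sim_{\tau_{n+1}}g$ for all $n$, so $f\sim_tg$.

Next, $q:W\to W$ is proper and surjective. By (ii), $H_n$ preserves $K_{n+1}$. So (\ref{limit}) and (i) give
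$$q^{-1}(K_{n+1})\subset B(K_{n+1},\tau_{n+1})\subset K_{n+2},$$
which proves properness. Likewise, if $g\in K_{n+1}$, then (\ref{stable}) shows that $H_m^{-1}(g)\in K_{n+2}$ for all $m\geq n$. Any accumulation point of this sequence is mapped by $q$ to $g$.

It follows that $q$ induces an equivariant homeomorphism $\bar q:W/\!\sim_t\;\to W$. Define
$$\Theta_0=\bar q^{\,-1}\circ q,\qquad\Theta_s=\bar q^{\,-1}\circ H_{1/s}\quad(0<s\leq1).$$
This family is continuous, $\Theta_0$ is the projection, and (1) holds. Since $q$ and the $H_r$ are the identity on $A$, so does (3). For (2), let $n=\lfloor1/s\rfloor$, and suppose that $g$ belongs to the class $\Theta_s(f)$. Then $q(g)=H_{1/s}(f)$, so $g\sim_{\tau_{n+1}}f$ by (\ref{stable}) and (\ref{limit}). Finally, $\tau_{n+1}\leq t+1/(n+1)<t+s$.\qed

\subsection{Completing the proofs}

\begin{proof}[Proof of Theorem \ref{main}]
The statements about $\tilde\pi$ are the case $t=0$, $W=\cP_d$ of Theorem \ref{general}, with $\Gamma$ trivial. For $\pi$, let $\Gamma$ be the group of rotations, and let $A\subset\cP_d$ be the preimage of the given closed set. If $f\in A$, then $B(f,0)$ is contained in the finite orbit $\Gamma f$. It is connected by Theorem \ref{cellular}, so it equals $\{f\}$. Theorem \ref{general} therefore applies, and the equivariant maps $\Theta_s$ descend to the required maps $\theta_s:\cM_d\to\cB_d$.
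\end{proof}

\begin{proof}[Proof of Corollary \ref{loci}]
For (1), apply Theorem \ref{general} to the preimage $W$ of $O$ in $\cP_d$, with $t=0$ and $A=\emptyset$, and divide by the group of rotations.

Part (2) follows from Theorem \ref{cellular} and the Vietoris-Begle theorem \cite[Theorem 6.9.15]{Sp}: a closed continuous surjection between paracompact Hausdorff spaces, whose fibers have the \v Cech cohomology of a point, induces an isomorphism on \v Cech cohomology. Here the spaces are metrizable, and the map is closed because $\pi$ is proper.

For (3), the homeomorphism $\theta_{1/2}$ preserves all critical heights greater than $1/2$. So it carries one locus onto the other.

For (4), let $\Gamma$ be generated by complex conjugation. If $f$ is real, the neighborhoods $C$ of $B(f,0)$ in \S\ref{cellularproof} are products of balls with orthogonal actions of $\Gamma$. Their fixed sets are again products of balls, so the real part of $B(f,0)$ is cellular in $\R^{d-1}$. The equivariant homeomorphisms $\Theta_s:\cP_d\to\tilde\cB_d$ identify the space $\R^{d-1}$ of real polynomials with the fixed set of $\Gamma$ in $\tilde\cB_d$. This fixed set contains the basin of every real polynomial. Conversely, if $\tilde\pi(f)$ is fixed, then $\Theta_s^{-1}(\tilde\pi(f))$ is a real polynomial in $B(f,s)$. Letting $s\to0$ and using Lemma \ref{closed}, we find a real polynomial in $B(f,0)$.
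\end{proof}

\medskip
These results concern the way the fibers of $\pi$ are approximated by cells from outside. They do not decide whether the fibers are path-connected, a point raised at the end of \cite{DP1}.

\end{document}
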